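\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\sumd}{\sideset{}{^*}\sum}

\title{Random spanning forests and the Cauchy--Schwarz inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  The arboreal gas is a random spanning forest with a weight $\beta>0$
  for each edge. Bauerschmidt, Crawford, Helmuth and Swan used
  supersymmetric hyperbolic sigma models to show that its connection
  probabilities on $\Z^2$ decay at least polynomially, for every
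  $\beta$. We give a two-page proof of this theorem that involves only
  finite sums. We cut the tree joining two vertices once at each scale,
  and use the Cauchy--Schwarz inequality to separate the odd cuts from
  the even ones. As a further application of the same identities, we
  show that the decay is in fact exponential for every $\beta$.
\end{abstract}

\maketitle

\section{The arboreal gas in two dimensions}

\subsection{Definition and main results}

Let $\G=(\Lambda,E)$ be a finite graph with edge weights
$\beta_{xy}=\beta_{yx}\geq 0$, and set $\beta_{xy}=0$ if $xy\notin E$.
The \emph{arboreal gas} gives each acyclic set of edges $F\subset E$
the probability
\begin{equation}
  \P[F]=\frac{w(F)}{Z},\qquad w(F)=\prod_{xy\in F}\beta_{xy},
\end{equation}
where $Z$ is the normalising constant. The \emph{trees} of $F$ are the
components of $(\Lambda,F)$, isolated vertices included. We identify
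them with their vertex sets, and write $a\conn b$ if one tree contains
both $a$ and $b$. When the graph is a finite subgraph $\Lambda$ of
$\Z^2$ and all of its edges have weight $\beta$, the measure is denoted
by $\P_{\Lambda,\beta}$.

Our purpose is to give an elementary proof of the following theorem of
Bauerschmidt, Crawford, Helmuth and Swan \cite[Theorem~1.3]{BCHS}.

\begin{theorem}\label{thm:poly}
  For every $\beta>0$ there is $c_\beta>0$, depending only on $\beta$,
  such that for every finite subgraph $\Lambda$ of $\Z^2$ containing
  $0$,
  \begin{equation}
    \P_{\Lambda,\beta}[0\conn j]\leq |j|^{-c_\beta}
    \qquad (j\in\Lambda\setminus\{0\}).
  \end{equation}
\end{theorem}

We deduce this from an inequality that holds on every finite weighted
graph. For $f\colon\Lambda\to\R$ and $S\subset\Lambda$, define the
Dirichlet energies
\begin{equation}
  D_S(f)=\sum_{x\in S}\sum_{y\in S}\beta_{xy}\bigl(f(y)-f(x)\bigr)^2,
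  \qquad D(f)=D_\Lambda(f).
\end{equation}
Call functions $f_1,\dots,f_n\colon\Lambda\to\R$ \emph{nested from $a$
to $b$} if $f_k(a)=0$ and $f_k(b)=1$ for all $k$, and if for every edge
$xy$ and every $k\geq2$,
\begin{equation}\label{e:nested}
  f_k(x)\neq f_k(y)\quad\Longrightarrow\quad f_{k-1}(x)=f_{k-1}(y)=1.
\end{equation}
Thus each function varies only where its predecessor has already
reached the value $1$.

\begin{proposition}\label{prop:main}
  If $f_1,\dots,f_n$ are nested from $a$ to $b$, then
  \begin{equation}\label{e:main}
    \P[a\conn b]^2\leq D(f_1)\cdots D(f_n).
  \end{equation}
\end{proposition}

On $\Z^2$ there is room between $0$ and $j$ for order $\log|j|$ nested
functions of energy at most $1/4$, and this gives
Theorem~\ref{thm:poly}.

With some additional work the method yields a stronger result, which
is not needed for Theorem~\ref{thm:poly}. Write $\|x\|$ for the
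$\ell^\infty$ norm, and let $B_r=\{x\in\Z^2:\|x\|\leq r\}$ and
$\partial B_r=\{x\in\Z^2:\|x\|=r\}$.

\begin{theorem}\label{thm:exp}
  For every $\beta>0$ there is $L_\beta<\infty$ such that, for every
  finite subgraph $\Lambda$ of $\Z^2$ containing $0$ and every integer
  $r\geq1$,
  \begin{equation}\label{e:exp}
    \P_{\Lambda,\beta}[0\conn\partial B_r]\leq 16\cdot 2^{-r/L_\beta}.
  \end{equation}
  One can take $\log L_\beta\leq C(1+\beta)\log(2+\beta)$ with an
  absolute constant $C$.
\end{theorem}

\begin{corollary}\label{cor:finite}
  Under any weak limit of measures $\P_{\Lambda_n,\beta}$ with
  $\Lambda_n\uparrow\Z^2$, the tree of each vertex has finite expected
  size. In particular, almost surely there is no infinite tree.
\end{corollary}

For translation-invariant limits, the last assertion is
\cite[Corollary~1.4]{BCHS}.

\subsection{Context and comparison of proofs}

The only earlier proof of Theorem~\ref{thm:poly} that we know of is the
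original one, which has four stages. Connection probabilities are first
written as Grassmann integrals, following \cite{CJSSS}, and these are
read as correlations of the $\mathbb{H}^{0|2}$ sigma model.
Supersymmetric localisation turns them into correlations of the
$\mathbb{H}^{2|4}$ model. Horospherical coordinates then give an
ordinary integral involving a determinant to the power $3/2$. Finally,
this integral is bounded by adapting an estimate of Sabot \cite{Sabot}
for the vertex-reinforced jump process.

The proof below uses none of these stages and relies on no outside
result. It works with the \emph{flux} of a function between two
disjoint sets of vertices,
\begin{equation}\label{e:flux}
  \Phi_f(S,S')=\sum_{x\in S}\sum_{y\in S'}\beta_{xy}\bigl(f(y)-f(x)\bigr).
\end{equation}
Deleting $n$ edges from the path between $a$ and $b$ breaks their tree
into a chain of $n+1$ trees. For nested functions this gives the exact
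formula
\begin{equation}\label{e:chain}
  \P[a\conn b]
  =\E\sumd_{\substack{T_0,\dots,T_n\\ a\in T_0,\ b\in T_n}}\
  \prod_{k=1}^n\Phi_{f_k}(T_{k-1},T_k).
\end{equation}
Here and below, a starred sum runs over ordered tuples of distinct
trees of the random forest $F$. The factors with $k$ odd involve
disjoint pairs of trees, and so do the factors with $k$ even. After
these two groups are separated by the Cauchy--Schwarz inequality, each
pair can be glued back together, and its squared flux becomes a
Dirichlet energy. This proves \eqref{e:main}.

Exponential decay was predicted in \cite{CJSSS}; see
\cite[Conjecture~1.7]{BCHS}. We are not aware of an earlier proof that
covers all $\beta$. The conjecture also asserts that the logarithm of
the correlation length is of order $\beta$ as $\beta\to\infty$. We do
not prove this part: Theorem~\ref{thm:exp} gives only an upper bound,
of order $\beta\log\beta$.

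\subsection{Related literature}

The identities we use for a single cut, Lemma~\ref{lem:cut}(i) and
\eqref{e:square}, are forms of Kirchhoff's description of electrical
currents by spanning trees \cite{Kirchhoff}. For example,
\eqref{e:square} expresses that Kirchhoff's projection onto the cut
space fixes gradients; see \cite{Biggs} or \cite[Section~7.2]{dJS} for
this projection. The ordered sums that arise from several cuts are
discrete versions of Chen's iterated integrals \cite{Chen}. The
factorisation \eqref{e:factor} is the familiar fact that, given their
vertex sets, the trees of the arboreal gas are independent weighted
spanning trees. An infinite-volume version of it is central to the work
of Halberstam and Hutchcroft \cite{HH} on uniqueness of the infinite
tree. That infinite trees do occur for large $\beta$ in dimensions
$d\geq3$ was shown by Bauerschmidt, Crawford and Helmuth \cite{BCH}.

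Obtaining a power law from logarithmic test functions goes back to
McBryan and Spencer \cite{MS}. For reinforced walks, power laws were
proved in this spirit in \cite{MR,Sabot,KP}.

Exponential decay for the two-dimensional $O(n)$ models with $n\geq3$
was recently proved by OpenAI \cite{OAI} and by Ding, Huang and Yang
\cite{DHY}. Our proof of Theorem~\ref{thm:exp} shares its broad plan
with \cite{DHY}: a loss of volume improves an energy estimate, which
makes annulus crossings unlikely, and coarse graining concludes. The
estimates themselves are different, and no result of these papers is
used.

\subsection{Outline}

Section~\ref{sec:flux} proves Proposition~\ref{prop:main}, and
Section~\ref{sec:poly} deduces Theorem~\ref{thm:poly}. A reader
interested only in that theorem can stop there.
Section~\ref{sec:cross} proves the crossing estimate behind
Theorem~\ref{thm:exp}. The standard steps from this estimate to
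Theorem~\ref{thm:exp} and Corollary~\ref{cor:finite} are given in
Appendix~\ref{app:coarse}.

\section{Flux representation}\label{sec:flux}

In this section $\G$ is any finite weighted graph. For non-empty
$S\subset\Lambda$, let $\tau(S)$ be the total weight of the spanning
trees of the subgraph induced by $S$; in particular $\tau(\{x\})=1$.
Let $\rho(S)$ be the total weight of the forests of the subgraph
induced by $\Lambda\setminus S$, divided by $Z$. Then, for disjoint
non-empty sets $S_0,\dots,S_n$,
\begin{equation}\label{e:factor}
  \P[S_0,\dots,S_n\text{ are trees of }F]
  =\tau(S_0)\cdots\tau(S_n)\,\rho(S_0\cup\dots\cup S_n).
\end{equation}
Sums over $S=S_0\sqcup\dots\sqcup S_n$ run over ordered partitions of
$S$ into non-empty parts.

\subsection{Cutting a tree}

Both of the identities that we need come from the next lemma.

\begin{lemma}\label{lem:cut}
  Let $a,b\in S\subset\Lambda$ and $f_1,\dots,f_n\colon\Lambda\to\R$,
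  and set
  \begin{equation}
    X=\sum_{\substack{S=S_0\sqcup\dots\sqcup S_n\\ a\in S_0,\ b\in S_n}}
    \tau(S_0)\cdots\tau(S_n)\prod_{k=1}^n\Phi_{f_k}(S_{k-1},S_k).
  \end{equation}
  \begin{enumerate}
  \item[(i)] If $n=1$, then $X=\tau(S)\bigl(f_1(b)-f_1(a)\bigr)$.
  \item[(ii)] If $f_1,\dots,f_n$ are nested from $a$ to $b$, then
    $X=\tau(S)$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Expand each $\tau$ and each $\Phi$. A term of $X$ then consists of a
  partition, a spanning tree of each part, and for each $k$ an edge
  directed from $S_{k-1}$ to $S_k$. Together these form a spanning tree
  $t$ of $S$ whose path from $a$ to $b$ traverses the $n$ directed
  edges in order. Conversely, deleting any $n$ edges from this path in
  any spanning tree of $S$ produces exactly one term. Writing
  $a=v_0,v_1,\dots,v_\ell=b$ for the path in $t$, we obtain
  \begin{equation}
    X=\sum_t w(t)\,\sigma_t(f_1,\dots,f_n),\qquad
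    \sigma_t(f_1,\dots,f_n)=\sum_{1\leq i_1<\dots<i_n\leq\ell}\
    \prod_{k=1}^n\bigl(f_k(v_{i_k})-f_k(v_{i_k-1})\bigr).
  \end{equation}
  For $n=1$ the sum $\sigma_t$ telescopes to $f_1(b)-f_1(a)$, which
  proves (i).

  Now let the functions be nested, with $n\geq2$. For fixed
  $i_2,\dots,i_n$, the sum of the first factor over $i_1<i_2$
  telescopes to $f_1(v_{i_2-1})$. By \eqref{e:nested}, this equals $1$
  whenever the second factor is non-zero. Hence
  $\sigma_t(f_1,\dots,f_n)=\sigma_t(f_2,\dots,f_n)=\dots=\sigma_t(f_n)=1$,
  which proves (ii).
\end{proof}

Multiply (ii) by $\rho(S)$ and sum over all $S$ containing $a$ and $b$.
By \eqref{e:factor}, the result is \eqref{e:chain}.

\subsection{Second moments of fluxes}

\begin{lemma}\label{lem:square}
  For every non-empty $S\subset\Lambda$ and every
  $f\colon\Lambda\to\R$,
  \begin{equation}\label{e:square}
    \sum_{S=S_0\sqcup S_1}\tau(S_0)\tau(S_1)\,\Phi_f(S_0,S_1)^2
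    =\tau(S)D_S(f).
  \end{equation}
  Consequently, for all $g_1,\dots,g_m\colon\Lambda\to\R$,
  \begin{equation}\label{e:pairs}
    \E\sumd_{T_1,T_1',\dots,T_m,T_m'}\ \prod_{k=1}^m\Phi_{g_k}(T_k,T_k')^2
    \leq\prod_{k=1}^m D(g_k).
  \end{equation}
\end{lemma}

\begin{proof}
  To get \eqref{e:square}, take $f_1=f$ in Lemma~\ref{lem:cut}(i),
  multiply by $\beta_{ab}(f(b)-f(a))$, and sum over $a,b\in S$.

  For \eqref{e:pairs}, write the expectation using \eqref{e:factor},
  fix the unions $U_k=T_k\cup T_k'$, and apply \eqref{e:square} to each
  of them. This shows that the left-hand side equals
  \begin{equation}
    \sum_{U_1,\dots,U_m\text{ disjoint}}\rho(U_1\cup\dots\cup U_m)
    \prod_{k=1}^m\tau(U_k)D_{U_k}(g_k)
    =\E\sumd_{T_1,\dots,T_m}\ \prod_{k=1}^m D_{T_k}(g_k).
  \end{equation}
  The trees of a forest are disjoint, so $\sum_T D_T(g_k)\leq D(g_k)$,
  and \eqref{e:pairs} follows.
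\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}

Call a tuple $(T_0,\dots,T_n)$ appearing in \eqref{e:chain} a
\emph{chain}. The Cauchy--Schwarz inequality, applied jointly to the
expectation and the sum in \eqref{e:chain}, gives
\begin{equation}\label{e:CS}
  \P[a\conn b]^2\leq
  \Biggl(\E\sum_{\text{chains}}\ \prod_{k\text{ odd}}\Phi_{f_k}(T_{k-1},T_k)^2\Biggr)
  \Biggl(\E\sum_{\text{chains}}\ \prod_{k\text{ even}}\Phi_{f_k}(T_{k-1},T_k)^2\Biggr).
\end{equation}
The pairs $(T_{k-1},T_k)$ with $k$ odd have no tree in common, and each
of $T_1,\dots,T_{n-1}$ occurs in one of them. Given $F$, these pairs
determine the chain, because $T_0$ and $T_n$ must be the trees of $a$
and $b$. By \eqref{e:pairs}, the first factor in \eqref{e:CS} is
therefore at most $\prod_{k\text{ odd}}D(f_k)$. For the same reason the
second factor is at most $\prod_{k\text{ even}}D(f_k)$. (If $n=1$, this
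product is empty and there is at most one chain.) \qed

\section{Polynomial decay in two dimensions}\label{sec:poly}

It remains to choose the nested functions.

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
  Let $M=\lceil e^{96\beta}\rceil\geq2$, and for $k\geq1$ define
  \begin{equation}\label{e:fk}
    f_k(x)=
    \begin{cases}
      0 & \|x\|\leq M^{k-1},\\
      \log_M\|x\|-(k-1) & M^{k-1}\leq\|x\|\leq M^k,\\
      1 & \|x\|\geq M^k.
    \end{cases}
  \end{equation}
  For $r\geq1$ there are $4(2r+1)\leq12r$ edges of $\Z^2$ between
  $\partial B_r$ and $\partial B_{r+1}$. Since $r\log(1+1/r)\leq1$,
  \begin{equation}
    D(f_k)\leq\frac{2\beta}{(\log M)^2}\sum_{r=M^{k-1}}^{M^k-1}
    12r\Bigl(\log\frac{r+1}{r}\Bigr)^2
    \leq\frac{24\beta}{(\log M)^2}\sum_{r=M^{k-1}}^{M^k-1}\log\frac{r+1}{r}
    =\frac{24\beta}{\log M}\leq\frac14.
  \end{equation}
  Let $n\geq0$ be such that $M^n\leq\|j\|<M^{n+1}$. An edge along which
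  $f_k$ varies has both endpoints of norm at least $M^{k-1}$, so
  $f_1,\dots,f_n$ are nested from $0$ to $j$. By
  Proposition~\ref{prop:main}, or trivially if $n=0$,
  \begin{equation}\label{e:power}
    \P_{\Lambda,\beta}[0\conn j]\leq2^{-n}\leq2\|j\|^{-\alpha},
    \qquad \alpha=\frac{1}{\log_2M}\in\Bigl[\frac{1}{1+139\beta},1\Bigr].
  \end{equation}

  To remove the prefactor $2$, note that every forest is obtained from
  a forest in which $0$ is isolated by adding some of the at most four
  edges at $0$. Hence $0$ is isolated with probability at least
  $(1+\beta)^{-4}$. Let $q=\max\{2^{-1/2},1-(1+\beta)^{-4}\}<1$. Using
  this observation for $n=0$ and \eqref{e:power} for $n\geq1$, we get
  $\P_{\Lambda,\beta}[0\conn j]\leq q^{n+1}$. As
  $|j|\leq2\|j\|\leq M^{2(n+1)}$, the theorem holds with
  $c_\beta=\log(1/q)/(2\log M)$.
\end{proof}

\section{Crossings of large annuli}\label{sec:cross}

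By \eqref{e:power}, trees have small density at large scales. A test
function therefore has small energy on any one tree, which makes that
tree easy to cut. In this section we combine this observation with a
bound on the number of large trees, and show that large annuli are
rarely crossed.

Throughout, $L\geq3$ is a power of $3$, the exponent $\alpha$ is as in
\eqref{e:power}, and $C$ denotes absolute constants. Let $A_L$ be the
event that $F$ contains a path from $B_L$ to $\partial B_{2L}$. It
depends only on the edges with both endpoints in $B_{2L}$.

\begin{proposition}\label{prop:cross}
  Let $\Lambda$ be a finite subgraph of $\Z^2$, and let $\omega$ be an
  acyclic configuration of the edges of $\Lambda$ that have no endpoint
  in $B_{6L}$. Then
  \begin{equation}\label{e:cross}
    \P_{\Lambda,\beta}[A_L\mid\omega]\leq C(1+\beta)^{5/4}L^{-\alpha/4}.
  \end{equation}
\end{proposition}

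\subsection{Boundary conditions}

By adding isolated vertices we may assume that $B_{6L}\subset\Lambda$.
Contract the edges that are present in $\omega$ and delete those that
are absent. Given $\omega$, the remaining edges are distributed as the
arboreal gas on the resulting graph $\G'$. This graph is planar, and no
vertex of $B_{6L}$ has been identified with another vertex. We merge
parallel edges by adding their weights, which does not change the law
of the partition into trees. For the rest of this section, trees and
the symbols $\P$, $\E$, $\tau$ and $\rho$ refer to $\G'$.

A function on $\Lambda$ that is constant outside $B_{6L}$ defines a
function on $\G'$ with the same energy. If $x,y\in B_{2L}$ and
$M^n\leq\|y-x\|$, then $M^n\leq4L$, so the translates $f_k(\cdot-x)$,
$k\leq n$, of \eqref{e:fk} equal $1$ outside $B_{6L}$. They are nested
from $x$ to $y$ on $\G'$, and as in \eqref{e:power} we obtain
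$\P[x\conn y]\leq2\|y-x\|^{-\alpha}$ for $x\neq y$. Hence
\begin{equation}\label{e:density}
  \E\sum_T|T\cap B_{2L}|^2=\sum_{x,y\in B_{2L}}\P[x\conn y]\leq CL^{4-\alpha}.
\end{equation}

\subsection{The number of crossing trees}

For integers $L\leq r<s\leq2L$, say that a set of vertices
\emph{crosses} $[r,s]$ if it meets both $\partial B_r$ and
$\partial B_s$. Let $N(r,s)$ be the number of trees that cross $[r,s]$.
Such a tree also meets $\partial B_p$ for $r<p<s$, since this set
separates $\partial B_r$ from $\partial B_s$ in $\G'$.

\begin{lemma}\label{lem:thirds}
  Suppose that $s=r+3u$ for an integer $u\geq1$, and let
  $R=\{x:r+u\leq\|x\|\leq r+2u\}$. Then
  \begin{equation}\label{e:thirds}
    \bigl(\E N(r,s)\bigr)^2\leq\frac{24\beta}{u^2}\,
    \E\bigl[N(r,r+u)+N(r+2u,s)\bigr]\;
    \E\sum_{T\text{ crosses }[r,s]}|T\cap R|.
  \end{equation}
\end{lemma}

\begin{proof}
  Let $f(x)=(\|x\|-r-u)/u$ on $R$, with $f=0$ on $B_{r+u}$ and $f=1$
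  outside $B_{r+2u}$. An edge along which $f$ varies has both endpoints
  in $R$, and so $D_S(f)\leq4\beta u^{-2}|S\cap R|$ for every $S$. Let
  $\mathcal P$ be the set of ordered pairs $(T,T')$ of distinct trees
  such that $T$ meets $\partial B_r$, $T'$ meets $\partial B_s$, and
  $\Phi_f(T,T')\neq0$.

  For each set $S$ that crosses $[r,s]$, choose
  $a\in S\cap\partial B_r$ and $b\in S\cap\partial B_s$ and apply
  Lemma~\ref{lem:cut}(i) to $f$. Bound each flux by its absolute value,
  multiply by $\rho(S)$, and sum over $S$. By \eqref{e:factor},
  \begin{equation}\label{e:first}
    \E N(r,s)\leq\E\sum_{(T,T')\in\mathcal P}|\Phi_f(T,T')|.
  \end{equation}
  Similarly, multiplying \eqref{e:square} by $\rho(S)$ and summing over
  the same sets $S$ gives
  \begin{equation}\label{e:second}
    \E\sum_{(T,T')\in\mathcal P}\Phi_f(T,T')^2
    \leq\E\sum_{T\text{ crosses }[r,s]}D_T(f)
    \leq\frac{4\beta}{u^2}\,\E\sum_{T\text{ crosses }[r,s]}|T\cap R|.
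  \end{equation}

  If $(T,T')\in\mathcal P$, then $T$ and $T'$ are joined by an edge of
  $\G'$ with both endpoints in $R$. Hence $T$ crosses $[r,r+u]$ and
  $T'$ crosses $[r+2u,s]$. Consider the simple graph whose vertices are
  the trees that cross one of these two intervals, with two trees
  adjacent if an edge of $\G'$ joins them. It is a minor of $\G'$, so
  it is planar and has at most three times as many edges as vertices.
  Therefore
  \begin{equation}\label{e:planar}
    |\mathcal P|\leq6\bigl(N(r,r+u)+N(r+2u,s)\bigr).
  \end{equation}
  Now apply the Cauchy--Schwarz inequality to \eqref{e:first}, and use
  \eqref{e:second} and \eqref{e:planar}.
\end{proof}

\begin{lemma}\label{lem:number}
  Let $K=2^{14}(1+\beta)$. For $u\in\{1,3,9,\dots,L\}$ and
  $L\leq r\leq2L-u$,
  \begin{equation}
    \E N(r,r+u)\leq KL/u.
  \end{equation}
\end{lemma}

\begin{proof}
  For $u=1$ we have $N(r,r+1)\leq|\partial B_r|=8r\leq16L$. Suppose the
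  bound holds for some $u<L$, and let $L\leq r\leq 2L-3u$. The last sum
  in \eqref{e:thirds} is at most $|R|\leq16L(u+1)\leq32Lu$, so
  \begin{equation}
    \bigl(\E N(r,r+3u)\bigr)^2
    \leq\frac{24\beta}{u^2}\cdot\frac{2KL}{u}\cdot32Lu
    =13824\,\beta K\Bigl(\frac{L}{3u}\Bigr)^2
    \leq\Bigl(\frac{KL}{3u}\Bigr)^2.
  \end{equation}
  This is the bound for $3u$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cross}]
  By the Cauchy--Schwarz inequality, Lemma~\ref{lem:number} and
  \eqref{e:density},
  \begin{equation}
    \E\sum_{T\text{ crosses }[L,2L]}|T\cap B_{2L}|
    \leq\bigl(\E N(L,2L)\bigr)^{1/2}\Bigl(\E\sum_T|T\cap B_{2L}|^2\Bigr)^{1/2}
    \leq CK^{1/2}L^{2-\alpha/2}.
  \end{equation}
  Insert this into \eqref{e:thirds} with $r=L$ and $u=L/3$. The other
  expectation on the right-hand side of \eqref{e:thirds} is at most
  $6K$ by Lemma~\ref{lem:number}. Thus
  $(\E N(L,2L))^2\leq C\beta K^{3/2}L^{-\alpha/2}$. Since
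  $N(L,2L)\geq1$ on $A_L$, this proves \eqref{e:cross}.
\end{proof}

\appendix

\section{Coarse graining and infinite volume}\label{app:coarse}

Because Proposition~\ref{prop:cross} is uniform in $\omega$, the usual
Peierls argument on blocks applies without any correlation inequality.

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
  Let $L=L_\beta\geq3$ be the least power of $3$ for which the
  right-hand side of \eqref{e:cross} is at most $\varepsilon=8^{-81}$.
  Since $1/\alpha\leq1+139\beta$, we have
  $\log L\leq C(1+\beta)\log(2+\beta)$.

  Call $z\in\Z^2$ \emph{bad} if $F$ contains a path from $Lz+B_L$ to
  $Lz+\partial B_{2L}$. Proposition~\ref{prop:cross} applies to this
  event after translating $\Lambda$. If $\|z-z'\|\geq9$, the boxes
  $Lz+B_{6L}$ and $Lz'+B_{2L}$ are disjoint. By successive
  conditioning, $m$ distinct sites in one coset of $9\Z^2$ are thus all
  bad with probability at most $\varepsilon^m$. There are $81$ cosets,
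  so any $k$ distinct sites are all bad with probability at most
  $\varepsilon^{k/81}=8^{-k}$.

  The bound \eqref{e:exp} is trivial for $r\leq4L$. Let $r>4L$, and
  suppose that $F$ contains a path $\gamma$ from $0$ to $\partial B_r$.
  No translate of $B_{2L}$ contains $\gamma$, so the site
  $z(x)=(\lfloor x_1/L\rfloor,\lfloor x_2/L\rfloor)$ is bad for every
  $x\in\gamma$. As $x$ moves along $\gamma$, the site $z(x)$ stays put
  or makes nearest-neighbour steps, and it travels from $0$ to a site
  of norm at least $k=\lfloor r/L\rfloor$. Hence one of the at most
  $4^k$ self-avoiding walks of $k$ steps from $0$ visits only bad
  sites. This has probability at most
  $4^k8^{-k}\leq2\cdot2^{-r/L}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
  By translating $\Lambda$, the bound \eqref{e:exp} holds for the event
  $x\conn x+\partial B_r$ for every vertex $x$. This event depends on
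  finitely many edges, so the bound passes to any weak limit. The tree
  of $x$ then has expected size at most
  $1+\sum_{r\geq1}8r\cdot16\cdot2^{-r/L_\beta}<\infty$.
\end{proof}

\end{document}
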